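# The k-edge-connected components of a digraph in near-linear time, for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two vertices of a digraph are *k-edge-connected* if there are k edge-disjoint paths from each to the other. We give a Las Vegas algorithm that computes the classes of this relation in expected time $2^{O(k^2)}(m+n)\log^{2+\varepsilon}n$, for any fixed $\varepsilon>0$. Near-linear time was previously known only for $k\le3$. For $k=4$ the best bound was $O(m\sqrt n\log n)$, and for fixed $k\ge5$ no subquadratic algorithm was known for general digraphs.

## 1. Introduction

Let $G$ be a digraph with $n$ vertices and $m$ edges, with parallel edges allowed. Let $\lambda(u,v)$ be the maximum number of edge-disjoint $u$–$v$ paths. The condition $\min\{\lambda(u,v),\lambda(v,u)\}\ge k$ defines an equivalence relation. Its classes are called *blocks* by Georgiadis, Italiano, Laura and Parotsidis [1], and *k-edge-connected components* in later work. The best previous bounds for computing them are as follows.

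| $k$ | Time | Source |
|---|---|---|
| 2 | $O(m+n)$ | Georgiadis, Italiano, Laura, Parotsidis [1] |
| 3 | $O(m+n)$ | Georgiadis, Italiano, Kosinas [2] |
| 4 | $O(m\sqrt n\log n)$, Monte Carlo | Georgiadis, Kipouridis, Kosinas, Papadopoulos, Parotsidis [3] |
| fixed $k\ge5$ | $O(mn)$, or $\tilde O(n^\omega)$ | Nagamochi, Watanabe [4]; Akmal, Jin [5] |

The paper [3] also achieves $O(k^2m\sqrt n\log n)$ when the whole graph is $(k-2)$-edge-connected. It leaves open whether $o(mn)$ time is possible in general digraphs for any fixed $k>4$. For undirected graphs, Korhonen [6] achieves linear time for every fixed $k$.

We prove the following. Throughout, $\log x$ means $\max\{2,\log_2x\}$.

**Theorem 1.** For every $k\ge4$, the $k$-edge-connected components of an arbitrary digraph can be computed by a Las Vegas algorithm in expected time
$$2^{O(k^2)}\,(m+n)\log^2 n\,(\log\log n)^{k-4}.$$
For every fixed $\varepsilon>0$, this is at most $2^{O(k^2)}(m+n)\log^{2+\varepsilon}n$.

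For $k=4$ the bound is $O((m+n)\log^2n)$. It is $(m+n)^{1+o(1)}$ for all $k=o(\sqrt{\log n})$. We also obtain two further results.

**Theorem 2.** Given a digraph and a vertex $s$, the values $\min\{k,\lambda(s,v)\}$ for all $v\ne s$ can be computed by a Las Vegas algorithm in expected time $2^{O(k^2)}(m+n)\log n$.

A near-linear bound for this problem, for every fixed $k$, was known for acyclic digraphs [7].

**Corollary 3.** In expected time $2^{O(k^2)}(m+n)\log^{3+\varepsilon}n$ one can build a data structure that decides, in time $2^{O(k)}\log n$, whether two given vertices are joined by $k$ internally vertex-disjoint paths in each direction.

Our algorithms are randomized and exponential in $k^2$. They do not supersede the linear-time algorithms for $k\le3$, or the bounds polynomial in $k$ when $k$ is large.

**Method and credits.** The proof has three parts.

1. We compute the important cuts from a source set to *all* sinks in near-linear total time (Section 3).
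2. We use these cuts to build small networks that preserve small cuts (Section 4).
3. We reduce the problem for $k$ to instances of the problem for $k-1$ of small total size (Sections 5 and 6).

Important cuts and their branching enumeration are due to Marx [8] and Chen, Liu and Lu [9]. Local search by augmenting paths follows [10, 11]. Strong components inside important cuts from a random sample were used by Anand, Saranurak and Wang [12] in a polynomial-time construction of fault-tolerant oracles. The Picard–Queyranne residual graph [13] of a sampled vertex is used in [3]. Our sparsifier keeps a set of essential edges and bypasses the rest, in the spirit of [14, 15]. Lemma 12 combines the anti-isolation argument (see [16]) with Clarkson–Shor sampling [17].

Apart from textbook facts, we use two results without proof. The linear-time algorithm for $k=3$ [2] saves a factor $(\log\log n)^2$ in Theorem 1. Universal sets [18] are used in Corollary 3.

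## 2. Preliminaries

A *network* is a directed multigraph whose edges are *soft* (capacity 1) or *hard* (capacity $\infty$). Loops are discarded. Its size $|G|$ is its number of vertices plus edges.

For a vertex set $X$, let $\partial X$ be the set of edges **entering** $X$, and let $d(X)$ be their total capacity. The function $d$ is submodular:
$$d(X\cap Y)+d(X\cup Y)\le d(X)+d(Y).$$

Write $u\equiv_h v$ if no set $X$ with $d(X)\le h$ contains exactly one of $u,v$. Equivalently, $u$ and $v$ remain strongly connected after any deletion of at most $h$ soft edges. This relation is unchanged when all edges are reversed, and it can be computed in each strong component separately. By Menger's theorem, Theorem 1 asks for the classes of $\equiv_{k-1}$ when all edges are soft.

A network is *binary* if all in-degrees are at most 2. To *expand* a vertex is to replace it by a hard directed cycle with one vertex for each incident edge; one cycle vertex keeps the old name. No set of finite capacity splits the cycle, so the finite cuts are unchanged. Expanding all vertices makes both the network and its reverse binary, and increases the size by a constant factor.

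We work on a word RAM. Scratch arrays are time-stamped, so a local search pays only for what it visits.

### Important cuts

Fix a nonempty source set $S$. For a set $F$ of soft edges, let $U(F)$ be the set of vertices not reachable from $S$ in $G-F$. Then $\partial U(F)\subseteq F$. We call $F$ an *$S$–$v$ cut* if $v\in U(F)$. Put
$$r(A)=\min\{d(X):A\subseteq X\subseteq V\setminus S\},$$
with $r(A)=\infty$ if $A$ meets $S$.

If $r(A)<\infty$, submodularity gives a unique largest minimizer, denoted $\mathrm{cl}(A)$. A set $X\subseteq V\setminus S$ is *closed* if $d(X)<\infty$ and every proper superset avoiding $S$ has larger $d$. Thus $\mathrm{cl}(A)$ is closed.

A set $R\ni v$ is *$v$-rooted* if all its vertices reach $v$ within $R$. For $v\in X$, let $X_v$ be the largest $v$-rooted subset of $X$. Then $\partial X_v$ consists of the edges of $\partial X$ with head in $X_v$.

A $v$-rooted set $R\subseteq V\setminus S$ with $d(R)<\infty$ is *important for $v$* if every $v$-rooted proper superset avoiding $S$ has larger $d$. The *table* of $v$ is
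$$\mathcal I_S^h(v)=\{\partial R: R\text{ is important for }v,\ d(R)\le h\}.$$
It is empty for $v\in S$. We omit the subscript when $S$ is clear.

**Lemma 4.**

(a) Let $X$ be closed. Then $d(X\cap Y)\le d(Y)$ for every $Y$ avoiding $S$, and $\mathrm{cl}(A)\subseteq X$ for every $A\subseteq X$.

(b) Let $X$ be closed and $F=\partial X$. Then $X=U(F)$. For $v\in X$, the set $X_v$ is important for $v$ and consists of the vertices that reach $v$ in $G-F$. Each $e\in\partial X_v$ lies on an $S$–$v$ path that meets $F$ only in $e$.

(c) Let $R$ be $v$-rooted and avoid $S$, with $d(R)<\infty$. Then $\mathrm{cl}(R)_v$ is important for $v$, contains $R$, and has $d(\mathrm{cl}(R)_v)\le d(R)$.

(d) Let $R$ be important for $v$ and $F=\partial R$. Then $U(F)$ is closed, $\partial U(F)=F$, and $R=U(F)_v$. Moreover, $F$ is an inclusion-minimal $S$–$v$ cut. We write $R=R(v,F)$.

(e) Let $X$ be closed, $F=\partial X$ and $|F|\le h$. Then $v\in X$ if and only if $F$ contains a member of $\mathcal I^h(v)$. This member is unique and equals $\partial X_v$. We denote it by $F|_v$.

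*Proof.* (a) We have $d(X\cup Y)\ge d(X)$, strictly if $Y\not\subseteq X$. Submodularity gives $d(X\cap Y)\le d(Y)$, strictly if $Y\not\subseteq X$ and $d(Y)<\infty$. For the second claim take $Y=\mathrm{cl}(A)$.

(b) Since $X\subseteq U(F)$ and $d(U(F))\le|F|$, closedness gives $X=U(F)$. So the tails of $F$ are reachable from $S$ in $G-F$. A path to $v$ avoids $F$ exactly when it stays in $X$. These two facts give the description of $X_v$ and the required paths.

Now let $R'\supseteq X_v$ be $v$-rooted and avoid $S$, with $d(R')\le d(X_v)$. Since $\partial(X\cup R')\subseteq\partial R'\cup(F\setminus\partial X_v)$, we get $d(X\cup R')\le d(X)$. Hence $R'\subseteq X$, and so $R'=X_v$.

(c) This follows from (b).

(d) Let $X=\mathrm{cl}(R)$. By (c), $X_v=R$. So $F\subseteq\partial X$, and equality holds because $d(X)\le d(R)$. Now apply (b), whose paths show minimality.

(e) If $F$ contains an $S$–$v$ cut, then $v\in U(F)=X$. If $v\in X$, then $\partial X_v\in\mathcal I^h(v)$, and by (b) every $S$–$v$ cut contained in $F$ contains $\partial X_v$. Uniqueness follows from minimality. ∎

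In particular, $r(v)\le h$ exactly when $\mathcal I^h(v)$ is nonempty, and then $r(v)$ is the smallest size of a member.

## 3. Important cuts for all sinks

We first implement the standard enumeration locally. The source set $D$ is accessed only through *probes*, which are queries of the form "is $w\in D$?"

**Lemma 5.** In every network, $|\mathcal I_D^h(v)|\le4^h$. In a binary network with $v\notin D$, a deterministic procedure outputs at most $4^h$ $D$–$v$ cuts of size at most $h$, including all members of $\mathcal I_D^h(v)$. It receives $2^{O(h)}$ positive answers. It takes time $2^{O(h)}(p+1)$, where $p$ is the number of distinct vertices probed. Every probed vertex other than $v$ is the tail of an edge.

*Proof.* A state is a pair $(A,J)$, initially $(\{v\},\emptyset)$. Compute $r=r(A)$ in $G-J$, with source set $D$.

- If $r>h-|J|$, stop.
- Otherwise, if $r=0$, output $J$.
- Otherwise, find an edge $e=(a,b)$ of $G-J$ entering $\mathrm{cl}(A)$. Recurse on $(A,J+e)$ and, if $a\notin D$, on $(A+a,J)$.

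The first branch lowers $r$ by one, and the second raises it. So $2(h-|J|)-r$ drops in both branches. This quantity starts at most $2h$ and is positive whenever we branch. Hence there are at most $4^h$ leaves.

Let $F\in\mathcal I_D^h(v)$ and $X=U(F)$, and suppose $A\subseteq X$ and $J\subseteq F$. Then $X$ is closed in $G-J$, so $r\le h-|J|$ and $\mathrm{cl}(A)\subseteq X$. If we branch, then $e\in F$ or $a\in X$, so one branch preserves the supposition. When $r=0$, minimality of $F$ gives $J=F$. Thus $F$ is output.

To compute $r$, perform at most $h+1$ unit augmentations. Each searches backwards from $A$ in the residual network, probes the vertices it discovers, and stops at the first vertex of $D$.

For a maximum flow, $V\setminus\mathrm{cl}(A)$ is the set reachable from $D$ in the residual network. To find $e$, take a flow-carrying $D$–$A$ path and scan its vertices from the $A$ end. Run a backward residual search from each, never revisiting a vertex, until some search reaches $D$. The start vertex of that search is outside $\mathrm{cl}(A)$, and its successor on the path is inside. This gives $e$.

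Each state therefore receives $O(h+1)$ positive answers. Every edge examined, including every flow-carrying edge, has its head at a visited vertex. So each state takes time $O((h+1)(p+1))$. ∎

**Theorem 6.** In a binary network with $N$ vertices, all tables $\mathcal I_S^h(v)$ can be computed by a Las Vegas algorithm in expected time $2^{O(h^2)}N\log N$.

*Proof.* One graph search gives the tables $\mathcal I^0$. In phase $j=1,\dots,h$, we know all tables $\mathcal I^{j-1}$ and find the entries of size $j$.

For an edge set $F$, call $w$ *$F$-dead* if $F$ contains a member of $\mathcal I^{j-1}(w)$. This can be tested in time $2^{O(h)}$, and it implies $w\in U(F)$. Let $G_F$ be $G$ without $F$ and without the edges whose tails are $F$-dead. Every path from $S$ in $G-F$ lies in $G_F$. Lemma 4(e) gives:

> **(1)** Let $X$ be closed, with $F=\partial X$ of size $j$. The vertices of $X$ that are not $F$-dead are exactly the vertices $w$ with $F\in\mathcal I^j(w)$. If such a vertex reaches $w'$ within $X$, then $w'$ is also such a vertex.

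The last sentence holds because $X_w\subseteq X_{w'}$.

Process $V\setminus S$ in uniformly random order. When $v$ is processed, let $D$ consist of $S$ and the earlier vertices. The tables $\mathcal I^j(w)$ are known for all $w\in D$. The symbols $U$ and $\mathcal I$ continue to refer to $G$ and $S$.

**Step 1: generate candidates.** Call $\mathrm{Gen}(\emptyset)$, where $\mathrm{Gen}(J)$ does the following.

- Run Lemma 5 in $G_J$ with source set $D$, sink $v$ and budget $j-|J|$. For each output $F_1$, declare $J\cup F_1$ a *local candidate*.
- Consider each positively probed vertex $w$ and each $F'\in\mathcal I^j(w)$. If $|F'|=j$, declare $F'$ an *inherited candidate*. Otherwise, if $F'\not\subseteq J$ and $|J\cup F'|\le j$, call $\mathrm{Gen}(J\cup F')$.

The recursion has depth at most $j$ and branching $2^{O(h)}$. So there are $2^{O(h^2)}$ calls, candidates and positive answers.

We claim that every $F\in\mathcal I^j(v)$ of size $j$ becomes a candidate. Let $X=U(F)$, and consider a call with $J\subseteq F$.

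Suppose some positively probed $w$ lies in $X$. It is the tail of an edge of $G_J$, so it is not $J$-dead. Either $F|_w=F$, and $F$ is inherited, or we call $\mathrm{Gen}$ on $J\cup F|_w$, a strictly larger subset of $F$.

Otherwise the run of Lemma 5 is identical to its run with source set $D\setminus X\supseteq S$. All $J$-dead vertices lie in $X$, so every $Y\supseteq X$ has boundary $\partial Y\setminus J$ in $G_J$. Hence $X$ is closed in $G_J$ for the source set $D\setminus X$, with boundary $F\setminus J$. Each $e\in F\setminus J$ lies on an $S$–$v$ path that meets $F$ only in $e$, and this path lies in $G_J$. By Lemma 4(e), $F\setminus J$ is in the table of $v$ for $G_J$ and $D\setminus X$. So it is output, and $F$ is a local candidate. This proves the claim.

**Step 2: keep the candidates that are cuts.** Discard every candidate $F$ such that $|F|\ne j$ or $v$ is $F$-dead.

For a local candidate $F=J\cup F_1$ we have $G_F\subseteq G_J-F_1$. So no vertex of $D$ reaches $v$ in $G_F$, and $F$ is an $S$–$v$ cut. Search backwards from $v$ in $G_F$. Let $K(F)$ consist of the visited vertices and, implicitly, the $F$-dead vertices.

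An inherited candidate $F$ is the boundary of the closed set $X=U(F)$, and we must test whether $v\in X$. Throughout the phase we maintain *$F$-marks*, stored in lists at the vertices. The invariant is that the $F$-marked vertices are non-dead vertices of $X$, and that their in-neighbours in $G_F$ are also $F$-marked.

If $v$ is not $F$-marked, run a backward depth-first search from $v$ in $G_F$ that does not enter $F$-marked vertices. Halt on visiting a vertex $w\in D$ with $F\notin\mathcal I^j(w)$. By (1), this happens exactly when the search visits $D\setminus X$.

Let $O$ be the set of visited vertices reachable, along scanned edges, from a vertex on the final stack. If the search finishes without halting, then $O=\emptyset$. The halting vertex reaches all of $O$ in $G-F$, so $O\cap X=\emptyset$.

Every other visited vertex is fully scanned and is not in $S$. Each of its in-neighbours in $G-F$ is dead, marked, or another visited vertex outside $O$. Hence all these vertices lie in $X$. Give them $F$-marks, which preserves the invariant. Keep $F$ exactly if $v$ is now $F$-marked, and let $K(F)$ consist of the $F$-marked and $F$-dead vertices.

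Finally, for $F\in\mathcal I^{j-1}(v)$, let $K(F)$ be the set of $F$-dead vertices, which is $U(F)$.

Let $\mathcal L$ consist of $\mathcal I^{j-1}(v)$ and the kept candidates. It is a family of $S$–$v$ cuts that contains $\mathcal I^j(v)$. We always have $K(F)\subseteq U(F)$. If $F\in\mathcal I^j(v)$, then also $R(v,F)\subseteq K(F)$. For $|F|=j$ this holds because, by (1), each non-dead vertex of $R(v,F)$ reaches $v$ in $G_F$.

**Step 3: keep the important cuts.** For distinct $F,F'\in\mathcal L$, say that $F'$ *eliminates* $F$ if at least $|F'|$ edges of $F$ have their heads in $K(F')$. We claim that the members not eliminated are exactly those of $\mathcal I^j(v)$.

Suppose $F\notin\mathcal I^j(v)$. Let $R$ be the set of vertices that reach $v$ in $G-F$, so $\partial R\subseteq F$. Lemma 4(c) gives $F'\in\mathcal I^j(v)$ with $|F'|\le d(R)$ and $R\subseteq R(v,F')\subseteq K(F')$. So $F'$ eliminates $F$.

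Conversely, suppose $F'$ eliminates $F\in\mathcal I^j(v)$. Form $F''$ from $F$ by removing the edges with heads in $K(F')$ and adding $F'$. Then $|F''|\le|F|$ and $U(F'')\supseteq U(F)$. As $U(F)$ is closed, these two vertex sets are equal. So $F\subseteq F''$, and hence $F=F''\supseteq F'$. Minimality gives $F'=F$, a contradiction.

**Running time.** A mark is a pair $(w,F)$ with $F\in\mathcal I^j(w)$, so there are at most $4^hN$ marks. Each vertex of $U(F)$ visited by a depth-first search for $F$ gets a new mark. These visits cost $2^{O(h)}N$ in the whole phase.

A backward search in $G-F$ cannot move from $U(F)$ to its complement. So the visits outside $U(F)$ follow the fixed backward depth-first order from $v$ in $G-U(F)$, up to the first vertex of $D$. They do not depend on the marks.

Fix $v$, and regard the true tables as fixed data. Consider the following deterministic probing process. It performs Step 1 and the searches for local candidates. For each inherited candidate $F$ with $v\notin U(F)$, it also scans the fixed order above up to the first vertex of $D$. The process receives at most $q=2^{O(h^2)}$ positive answers. If it probes $p$ distinct vertices, the work for $v$ that is not charged to marks is $2^{O(h^2)}(p+1)$.

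Condition on $v$ being the $i$-th vertex processed. Then $D\setminus S$ is a uniformly random $(i-1)$-subset of $V\setminus(S+v)$. The answers to first-time probes in this set form a prefix of a uniformly random binary string with $i-1$ ones. Each of its $i$ possibly empty runs of zeros has expected length at most $N/i$. Thus $\mathbb E[p]=O(qN/i)$. Summing over $i$ and over the phases proves the theorem. ∎

**Proof of Theorem 2.** Keep at most $k$ parallel copies of each edge, expand all vertices, and apply Theorem 6 with $S=\{s\}$ and $h=k-1$. ∎

## 4. Two sparsification lemmas

The *trace* of a set $X$ on $Q$ is $X\cap Q$. Two networks that both contain $Q$ are *$h$-equivalent on $Q$* if, for each $j\le h$, their sets with $d\le j$ have the same traces on $Q$.

**Lemma 7.** Let $G$ be binary and $\emptyset\ne Q\subseteq V$. Let $Z_0$ be a set of soft edges that contains a member of $\mathcal I_Q^h(a)$ for every $a\notin Q$. Suppose the in-edges and the table $\mathcal I_Q^{2h}$ of any vertex can be retrieved in time $2^{O(h)}$.

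Then in time $2^{O(h)}(|Q|+|Z_0|)$ one can build a binary network $H$ that is $h$-equivalent to $G$ on $Q$ and satisfies $d_H(V(H)\setminus Q)\le d_G(V\setminus Q)$.

*Proof.* In this proof the source set is $Q$, and $\mathcal I=\mathcal I_Q^{2h}$. Discard the edges of $Z_0$ with head in $Q$, since they occur in no table. Define:

- $B$, the vertices outside $Q$ that are tails of edges of $Z_0$ or of edges with head in $Q$;
- $Z$, the union of $Z_0$ and of all members of $\mathcal I(b)$ for $b\in B$;
- $A$, the set $B$ together with the tails of edges of $Z$ that lie outside $Q$;
- for $a\in A$, the set $I(a)=\bigcap\{U(F):F\in\mathcal I(a),\ F\subseteq Z\}$.

The last intersection is over a nonempty family, by hypothesis. So $a\in I(a)\subseteq V\setminus Q$. The boundary $\partial I(a)\subseteq Z$ consists of the edges of these sets $F$ whose heads lie in $I(a)$. By Lemma 4(e), it can be computed in time $2^{O(h)}$.

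The vertices of $H$ are $Q\cup A$ and a new vertex $[e]$ for each $e\in Z$. Its edges are:

- a copy of each edge of $G$ with head in $Q$;
- for each $e\in Z$, a soft edge from the tail of $e$ to $[e]$, called the copy of $e$;
- for each $a\in A$ and $e\in\partial I(a)$, a hard edge $[e]\to a$.

Each edge of $G$ has at most one copy. The time bound and the inequality in the statement are immediate. Expanding the vertices of $A$ at the end makes $H$ binary. It remains to prove equivalence.

*From $H$ to $G$.* Let $d_H(Y)\le h$, and let $F$ be the set of edges whose copies enter $Y$. Let $X$ be the set of vertices not reachable from $Q\setminus Y$ in $G-F$. Then $d_G(X)\le d_H(Y)$. To show $X\cap Q=Y\cap Q$, it suffices to show $Y\cap(Q\cup A)\subseteq X$.

Suppose not. Take a shortest path in $G-F$ from $Q\setminus Y$ to $Y\cap(Q\cup A)$, and let $y$ be its end. If $y\in Q$, let $e$ be its last edge. If $y\in A$, let $e$ be an edge of the path in $\partial I(y)$; the hard edge $[e]\to y$ forces $[e]\in Y$. In both cases the copy of $e$ has its head in $Y$. Since $e\notin F$, the tail of $e$ is in $Y\cap(Q\cup A)$. This gives a shorter path, a contradiction.

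*From $G$ to $H$.* Fix a trace on $Q$ that is realized with $d\le h$. Among the sets with this trace and minimum $d$, let $X$ be inclusion-maximal.

For $b\in B\cap X$, choose $F\in\mathcal I_Q^h(b)$ with $F\subseteq Z_0$, and put $K=\mathrm{cl}(X\cap U(F))$. By Lemma 4(a), $K\subseteq U(F)$. By the definition of $\mathrm{cl}$, we have $d(X\cap K)\ge d(K)$. Hence $d(X\cup K)\le d(X)$, and so $K\subseteq X$.

Thus $K=X\cap U(F)$ is closed, and $\partial K\subseteq\partial X\cup F$ has at most $2h$ edges. The set $F_b=(\partial K)|_b\in\mathcal I(b)$ therefore satisfies
$$F_b\subseteq Z,\qquad F_b\subseteq\partial X\cup Z_0,\qquad b\in U(F_b)\subseteq X.$$
Put $W=\bigcup_{b\in B\cap X}U(F_b)$ and
$$Y=(X\cap Q)\ \cup\ (A\cap W)\ \cup\ \{[e]:e\in Z\text{ has its head in }W\}.$$
Note that $X\cap(Q\cup B)\subseteq Y$. We check that only copies of edges of $\partial X$ enter $Y$.

- Let $e\notin\partial X$ have its head in $X\cap Q$. Its tail is in $X\cap(Q\cup B)\subseteq Y$.
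- Let $e\in Z\setminus\partial X$ have its head in $U(F_b)$. If $e\notin F_b$, its tail is in $A\cap W$. If $e\in F_b$, then $e\in Z_0$, and its tail is in $X\cap(Q\cup B)$.
- Let $a\in A\cap U(F_b)$. Then $F_b|_a\subseteq Z$, so $I(a)\subseteq U(F_b)\subseteq W$. Hence $[e]\in Y$ for every $e\in\partial I(a)$.

Therefore $d_H(Y)\le d_G(X)$. ∎

The next lemma compresses sets with small boundary without being told what they are.

**Lemma 8.** Let $G$ be a binary network with $N$ vertices, let $\emptyset\ne T\subseteq V$, and let $\ell\ge1$. In expected time $2^{O(h^2)}N\log N$ one can build a network $H$, $h$-equivalent to $G$ on $T$, with the following property. For every family $W_1,\dots,W_p\subseteq V\setminus T$ with all $d(W_j)\le h$,
$$|H|\le2^{O(h)}\Big(N/\ell+p\ell+\big|V\setminus\textstyle\bigcup_jW_j\big|\Big).$$
In particular, $|H|\le2^{O(h)}N$.

*Proof.* Compute the tables $\mathcal I_T^h$. Let $Z_0$ be the union of the edge sets that occur in at least $\ell$ tables. Then $|Z_0|\le h4^hN/\ell$. Let $Q\supseteq T$ be the set of vertices that have no table entry contained in $Z_0$.

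Let $a\notin Q$, and take $F\in\mathcal I_T^h(a)$ with $F\subseteq Z_0$. Every $w\in U(F)$ has the entry $F|_w\subseteq Z_0$. So $R(a,F)$ avoids $Q$, and it remains important for the larger source set $Q$. We may therefore compute $\mathcal I_Q^{2h}$ by Theorem 6 and apply Lemma 7.

Each vertex of $W_j$ has in its table $\mathcal I_T^h$ one of the at most $2^h$ subsets of $\partial\,\mathrm{cl}(W_j)$, where the closure refers to $T$. For a vertex of $Q$, that subset occurs in fewer than $\ell$ tables. Hence $|W_j\cap Q|\le2^h\ell$, and the bound follows. ∎

## 5. Reducing the cut size by one

We now compute $\equiv_h$. For $h=0$ the classes are the strong components. For $h\ge1$, treat each nontrivial strong component separately and expand its vertices. So let $G$ be strongly connected with $N\ge2$ vertices, and let both $G$ and its reverse be binary.

### Levels and active vertices

Fix a vertex $s$. Order the vertices with $s$ first and the rest uniformly at random. Let $L=\lceil\log_2N\rceil$, and let $S_i$ consist of the first $\min\{2^i,N\}$ vertices. Thus $S_0=\{s\}$ and $S_L=V$.

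Let $r_i$ be the function $r$ for the source set $S_i$. It is nondecreasing in $i$. For $0\le i<L$, the vertices *active at level $i$* are
$$T_i=\{v: r_i(v)\le h\text{ and }r_i(v)<r_{i+1}(v)\}.$$

**Lemma 9.** Suppose $r_i(W)=r_{i+1}(W)<\infty$. Then every set $X$ avoiding $S_i$ has a subset $X'\supseteq X\cap W$ that avoids $S_{i+1}$ and has $d(X')\le d(X)$. In particular, $W\cap T_i=\emptyset$.

*Proof.* Let $K\supseteq W$ attain $r_{i+1}(W)$. Then $d(X\cup K)\ge r_i(W)=d(K)$, so $X'=X\cap K$ works by submodularity. For the last claim, apply this to a set attaining $r_i(v)$, for $v\in W$. ∎

### Cells and tasks

A *cell of level $i$* is a pair $(F,C)$, where $C$ is a strong component of $G-F$ and $F\in\mathcal I_{S_i}^h(v)$ for some $v\in C$. Its *region* is $R=R(v,F)$, the set of vertices that reach $C$ in $G-F$. By Lemma 4(b), $F$ is in the table of every vertex of $C$. So each vertex lies in at most $4^h$ cells of each level.

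A *task* is a tuple $(i,F,C,t)$ such that $(F,C)$ is a cell of level $i<L$ with region $R$, the set $C$ meets $T_i$, and $t\in R\cap S_{i+1}$.

Regions can overlap heavily. The next lemma handles a task in time that depends on $|C|$ rather than $|R|$.

**Lemma 10.** Given the tables $\mathcal I_{S_i}^{2h}$ and a task, one can build in expected time $2^{O(h^2)}|C|\log N$ a network of size $2^{O(h)}|C|$, called the *child* of the task. It contains $C\cap T_i$, and for $u,v\in C\cap T_i$ the following are equivalent:

- $u\not\equiv_{h-1}v$ in the child;
- some $X\subseteq R$ with $t\in X$ and $d_G(X)\le h$ contains exactly one of $u,v$.

*Proof.* We define a binary network $G'$, without building it. Take $G[R]$ and two new vertices $\sigma,\tau$. Add the edges of $F$, with their tails moved to $\sigma$, and a hard edge $t\to\tau$. Put $Q=C\cup\{\sigma,\tau\}$ and $P=R\setminus C$. No edge goes from $C$ to $P$, since its head would belong to $C$. Hence $d_{G'}(P)\le h$.

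*First sparsification.* Here $U$ and $\mathrm{cl}$ refer to $G$ and $S_i$. For $a\in P$, the $a$-rooted sets of $G'$ that avoid $Q$ are exactly the $a$-rooted subsets of $U(F)$ in $G$. They have the same boundaries in both networks.

If such a set $R'$ is important in $G$, it is clearly important in $G'$ for the source set $Q$. The converse also holds: by Lemma 4(a),(c), the set $\mathrm{cl}(R')_a$ lies in $U(F)$, contains $R'$ and has no larger boundary, so it equals $R'$.

Thus the table $\mathcal I_Q^{2h}(a)$ in $G'$ consists of those $F'\in\mathcal I_{S_i}^{2h}(a)$ with $R(a,F')\subseteq U(F)$. This inclusion holds exactly when all heads of $F'$ lie in $U(F)$, which Lemma 4(e) tests in time $2^{O(h)}$. The table contains $F|_a$.

So Lemma 7 applies with $Z_0=F$. In time $2^{O(h)}|C|$ it gives a binary network $H_1$ that is $h$-equivalent to $G'$ on $Q$, with
$$d_{H_1}(V(H_1)\setminus Q)\le h.\tag{2}$$

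*Second sparsification.* Apply Lemma 8 to $H_1$ with $T=(C\cap T_i)\cup\{\sigma,\tau\}$ and $\ell=L$. Call the result $H_2$. It is $h$-equivalent to $G'$ on $T$.

*Path reversal.* Since $G$ is strongly connected, $\sigma$ reaches $\tau$ in $G'$. By equivalence for $j=0$, it does so in $H_2$. Take a simple $\sigma$–$\tau$ path in $H_2$. Add a soft reverse edge for each of its edges, and delete its soft edges.

Let $Y$ contain $\tau$ and not $\sigma$. The path enters $Y$ once more often than it leaves $Y$. So a finite $d(Y)$ drops by exactly one, and an infinite $d(Y)$ stays infinite.

Finally, add hard edges from $\tau$ to all other vertices and from all other vertices to $\sigma$. The result is the child. Every nonempty proper vertex set of finite capacity now contains $\tau$ and not $\sigma$, and the new hard edges enter no such set.

Hence $u\not\equiv_{h-1}v$ in the child exactly when $H_2$ has a set with $d\le h$ that contains $\tau$, avoids $\sigma$, and contains exactly one of $u,v$. The same condition then holds for $G'$, where it is the second condition of the lemma. ∎

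### The algorithm

Perform the following steps on $G$ and on its reverse, with the same vertex $s$.

1. Choose the random order. Compute all tables $\mathcal I_{S_i}^{2h}$ and all sets $T_i$.
2. List the tasks and build their children.
3. Recursively compute $\equiv_{h-1}$ in each child. For each class $K$ of the child of $(i,F,C,t)$, *record* the set $K\cap C\cap T_i$.

Put two vertices in the same output class exactly when they belong to the same recorded sets. By partition refinement, this takes time linear in $N$ plus the total size of the recorded sets.

**Lemma 11.** For every outcome of the random choices, the output classes are the classes of $\equiv_h$.

*Proof.* We use induction on $h$. Suppose $u\equiv_hv$. The two vertices lie in the same sets with $d\le h$, so each $T_i$ contains both or neither. The same holds for each $C$, since $C$ is a strong component after deleting at most $h$ soft edges. If both lie in $C\cap T_i$, they are equivalent in the child by Lemma 10. So no recorded set separates them.

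Suppose $u\not\equiv_hv$, and take a separating set with $d\le h$. If it contains $s$, pass to its complement in the reverse network. After possibly swapping names, we have a set $X$ with
$$v\in X,\qquad u,s\notin X,\qquad d(X)\le h.$$
Choose such an $X$ inclusion-minimal. Then $X=X_v$.

Let $i$ be the largest index with $X\cap S_i=\emptyset$, and pick $t\in X\cap S_{i+1}$. We have $r_i(v)\le h$. If $r_i(v)=r_{i+1}(v)$, then Lemma 9 with $W=\{v\}$ contradicts the minimality of $X$. So $v\in T_i$.

By Lemma 4(c), $X\subseteq R(v,F)$ for some $F\in\mathcal I_{S_i}^h(v)$. Let $(F,C)$ be the cell with $v\in C$. Then $(i,F,C,t)$ is a task, and one of its recorded sets contains $v$. That set omits $u$: either $u\notin C\cap T_i$, or Lemma 10 applies to $X$. ∎

### Listing the tasks

At level $i$, build a digraph whose nodes are the pairs $(v,F)$ with $F\in\mathcal I_{S_i}^h(v)$. For each such node and each edge $(a,v)\notin F$, add an arc $(a,F|_a)\to(v,F)$. This digraph has in-degrees at most 2 and is built in time $2^{O(h)}N$.

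For $w\in R(v,F)$, an edge $(a,w)$ belongs to $F$ exactly when it belongs to $F|_w$. If it does not, then $(F|_w)|_a=F|_a$ by uniqueness. By induction along paths, the nodes that reach $(v,F)$ are exactly the nodes $(a,F|_a)$ with $a\in R(v,F)$.

The second coordinate can only grow along an arc. So the strong components of this digraph are the cells. For each $t\in S_{i+1}\setminus S_i$, one forward search from all nodes $(t,\cdot)$ finds the cells whose regions contain $t$.

Let $\eta_i(z)$ be the maximum of $|R\cap S_{i+1}|$ over the regions $R$ of the level-$i$ cells $(F,C)$ with $z\in C$. Put $\eta_i(z)=0$ if there is no such cell. Then the total time of these searches, and the sum of $|C|$ over all tasks, are both at most
$$2^{O(h)}\sum_{i<L}\sum_{z\in V}\big(1+\eta_i(z)\big).\tag{3}$$

## 6. Running time

**Lemma 12.** For all $i$ and $z$, we have $\mathbb E\big[(17/16)^{\eta_i(z)}\big]\le2\cdot8^h$. Consequently, the maximum of any fixed $p$ of these variables has expectation $O(h+\log p)$.

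*Proof.* Fix $q\ge1$. Call a $q$-element set $A\subseteq S'$ *isolable in $S'$* if some $z$-rooted set $R$ with $d(R)\le h$ has $R\cap S'=A$.

Any vertex set $S'$ has at most $8^{h+q}$ isolable $q$-subsets. To see this, add a new sole source $\rho$ with a soft edge to every vertex of $S'$. A witness $R$ for $A$ now has $d(R)\le h+q$. By Lemma 4(c), some member of $\mathcal I_{\{\rho\}}^{h+q}(z)$ contains all edges from $\rho$ to $A$. This table has at most $4^{h+q}$ members, each with at most $2^{h+q}$ subsets.

Now $\binom{\eta_i(z)}q$ is at most the number of $q$-sets $A\subseteq S_{i+1}\setminus S_i$ that are isolable in $S_i\cup A$. There are at most $\binom{2^i}q$ choices for the positions of $A$ in the order. Fix the positions and condition on the set $S_i\cup A$. Then $A$ is a uniformly random $q$-subset of $(S_i\cup A)-s$, which has at least $2^i$ elements. Hence
$$\mathbb E\binom{\eta_i(z)}q\le8^{h+q}.$$
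This also holds for $q=0$. Multiplying by $16^{-q}$ and summing over $q$ gives the first claim. For the second, bound the maximum of the exponentials by their sum and apply Jensen's inequality. ∎

Call a cell *big* if $|C|\ge L^4$. Call its tasks and their children big as well.

**Lemma 13.**

(a) The expected work outside recursive calls is $2^{O(h^2)}N\log^2N$.

(b) The expected total size of all children is $2^{O(h)}N\log N$.

(c) The expected total size of the big children is $2^{O(h)}N\log\log N$.

*Proof.* By Lemma 12, expression (3) has expectation $2^{O(h)}NL$. Together with Theorem 6 and Lemma 10, this gives (a) and (b).

For (c), let $\mathcal W$ be the family of regions of big cells, over all levels. Then $|\mathcal W|\le4^hN/L^3$. Let $\mu(z)$ be the number of sets $W\in\mathcal W$ such that $z$ is the head of an edge of $\partial W$. Then
$$\sum_z\mu(z)\le h4^hN/L^3.\tag{4}$$

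For a vertex $z$ that lies in some big cell, let $j(z)$ be the largest level of such a cell. Let $W(z)$ be the region of one such cell of that level. Call $z$ *exposed* at a level $i\le j(z)$ if $i=j(z)$ or $r_i(W(z))<r_{i+1}(W(z))$.

Since $r_{j(z)}(W(z))\le h$, each vertex is exposed at no more than $h+1$ levels. At every other level $i\le j(z)$, the set $W(z)$ avoids $S_i$, and by Lemma 9 it avoids $T_i$.

Fix a big task $(i,F,C,t)$, and use the notation of Lemma 10. Let
$$\mathcal W_C=\{W(z):z\in C\text{ is not exposed at level }i\}.$$
Each $W\in\mathcal W_C$ meets $C$ and misses the nonempty set $C\cap T_i$. Since $G[C]$ is strongly connected, $C$ contains the head of an edge of $\partial W$. Therefore $|\mathcal W_C|\le\sum_{z\in C}\mu(z)$.

No edge goes from $U(F)\setminus R$ to $R$. Together with Lemma 4(a), this gives, for $W\in\mathcal W_C$,
$$d_{G'}(W\cap R)=d_G(W\cap R)\le d_G(W\cap U(F))\le d_G(W)\le h.$$
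So $H_1$ has a set with $d\le h$ whose trace on $Q$ is $W\cap C$. This set avoids $T$.

Take one such set for each $W\in\mathcal W_C$, and add the set $V(H_1)\setminus Q$ from (2). These sets cover all vertices of $H_1$ except possibly $\sigma$, $\tau$ and the exposed vertices of $C$. By Lemma 8 and $|C|\ge L^4$, the child has size at most
$$2^{O(h)}\sum_{z\in C}\Big(\frac1L+L\mu(z)+\mathbf 1[z\text{ is exposed at level }i]\Big).$$

Put $\eta(z)=\max_i\eta_i(z)$. At each level, $z$ belongs to the set $C$ of at most $4^h\eta(z)$ tasks. Summing over tasks and using (4), the big children have total size at most
$$2^{O(h)}\sum_z\eta(z)\big(h+2+L^2\mu(z)\big)\ \le\ 2^{O(h)}\Big(\sum_z\eta(z)+\frac NL\max_z\eta(z)\Big).$$
By Lemma 12, $\mathbb E\,\eta(z)=O(h+\log L)$ and $\mathbb E\max_z\eta(z)=O(h+L)$. This proves (c). ∎

**Proof of Theorem 1.** Correctness is Lemma 11. Consider an input of size $M$ with budget $h\ge1$. Each recursive call uses fresh randomness. The recursion has depth $h$, and a child is at most $2^{O(h)}$ times as large as its parent. So the logarithm of every instance size is at most some $\Lambda=O(h^2+\log M)$. Below, factors $h^{O(h)}$ are absorbed into $2^{O(h^2)}$.

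*A crude bound.* By Lemma 13(b), the instances at depth $j$ have expected total size $(2^{O(h)}\Lambda)^jM$. Those at depth $h$ take linear time. By Lemma 13(a), the expected total time is
$$2^{O(h^2)}M\log^{h+1}M.\tag{5}$$

*The refined bound.* Call an instance *main* if it is reached from the input through big children only. By Lemma 13(c), the main instances at depth $j$ have expected total size $(2^{O(h)}\log\Lambda)^jM$. So their own expected work is
$$2^{O(h^2)}M\Lambda^2(\log\Lambda)^{h-1}.\tag{6}$$

The non-big children of main instances have expected total size $2^{O(h^2)}M\Lambda(\log\Lambda)^{h-1}$, by Lemma 13(b). Each has size $2^{O(h)}\Lambda^4$. By (5), solving one of them completely costs $2^{O(h^2)}(\log\Lambda)^{h+1}$ per unit of size. Their expected total cost is therefore
$$2^{O(h^2)}M\Lambda(\log\Lambda)^{2h}\le2^{O(h^2)}M\Lambda^2.$$
Here we used $(\ln x)^a\le a!\,x$ for $x\ge1$. Thus (6) bounds the entire expected running time.

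For $h\ge3$, stop the recursion at budget 2 and apply the deterministic linear-time algorithm for 3-edge-connected components [2]. To do so, replace each hard edge by three parallel edges and subdivide all edges. The depth becomes $h-2$, and the exponent $h-1$ in (6) becomes $h-3$.

Finally, set $h=k-1$ and keep at most $k$ parallel copies of each input edge. Then $M\le m+n$ and $\Lambda=O(k^2+\log n)$, which gives the stated bound. Its second form follows from $(\log\log n)^k\le(k/\varepsilon)^{O(k)}\log^\varepsilon n$ for $0<\varepsilon\le1$. ∎

**Proof of Corollary 3.** For $q\le n$, Naor, Schulman and Srinivasan [18] construct, deterministically and in time $2^{O(q)}n\log n$, a family of $2^{O(q)}\log n$ subsets of $V$ whose traces on each $q$-element set include all of its subsets. Take $q=\min\{n,k+1\}$.

For each member $A$, form $G_A$ by splitting every vertex outside $A$ into an in-copy and an out-copy, joined by one edge. Compute the $k$-edge-connected components of $G_A$ by the algorithm above. Answer "yes" to a query $u,v$ exactly if they share a component of $G_A$ for every member $A$ that contains both.

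If the required paths exist, they give edge-disjoint paths in each such $G_A$. Otherwise, by Menger's theorem, some set of at most $k-1$ edges and vertices other than $u,v$ meets all paths in one direction. Some member $A$ contains $u$ and $v$ and none of these vertices. In that $G_A$, the vertices $u$ and $v$ are not $k$-edge-connected. ∎
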